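\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\vr}{\varrho}
\newcommand{\uh}{\widehat u}
\newcommand{\Dt}{\Delta t}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}

\title[A mixed method for compressible Navier--Stokes]{Convergence of a mixed method for the compressible Navier--Stokes equations with physical adiabatic exponents}
\author{Claude}
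\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Karlsen and Karper showed that a mixed finite element method, coupled to an upwind scheme for the density, converges for the semi-stationary compressible Stokes system, in which inertia is neglected. We restore the inertial terms and prove convergence, along a subsequence, to a weak solution of the isentropic Navier--Stokes equations. The result holds for every adiabatic exponent $\gamma>1$ in two dimensions and every $\gamma\ge5/4$ in three, and so includes air. Unconditional convergence of a scheme to a weak solution of the three-dimensional system was previously known for $\gamma>3$. The method uses neither artificial pressure nor any diffusion beyond upwinding, and it allows no-slip as well as Navier-slip boundary conditions.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

We establish convergence of a fully discrete method for the system
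\begin{align}
\vr_t+\Div(\vr u)&=0,\label{cont}\\
(\vr u)_t+\Div(\vr u\otimes u)-\mu\Delta u-\lambda D\Div u+Dp(\vr)&=f\label{mom}
\end{align}
in $\Om_T=(0,T)\times\Om$, where $\Om\subset\R^N$ is a bounded, connected Lipschitz polygon or polyhedron. The pressure is $p(\vr)=a\vr^\gamma$ with $a>0$. We assume that $\mu>0$, $\mu+\lambda>0$ and $f\in L^2(\Om_T)$. The initial density and momentum satisfy
\begin{equation}\label{data}
0\le\vr_0\in L^\gamma(\Om),\qquad m_0=0\text{ on }\{\vr_0=0\},\qquad |m_0|^2/\vr_0\in L^1(\Om).
\end{equation}
We treat two boundary conditions.
\begin{itemize}
\item[(S)] Navier slip: $u\cdot\nu=0$ and $\Curl u\times\nu=0$ (read $\Curl u=0$ if $N=2$). Here $\Om$ is assumed convex, so that the divergence and the curl control the $H^1$ norm.
\item[(D)] No slip: $u=0$.
\end{itemize}

Karlsen and Karper \cite{KK1} omit the first two terms of \eqref{mom} and impose Navier slip. They prove that a method based on N\'ed\'elec elements and upwinding converges for all $\gamma>1$. Related simplified models are treated in \cite{KK2,KK3}. For the full system in three dimensions, Karper \cite{K} proved convergence of a Crouzeix--Raviart scheme with added density diffusion, provided that $\gamma>3$. Real gases have $\gamma\le5/3$.

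The results we know of for smaller $\gamma$ are of a different kind. They give convergence to dissipative measure-valued solutions \cite{FL}, or assume that a smooth solution exists \cite{GHMN}, or concern the stationary equations \cite{PS}. The recent theorem \cite{FLSY} for heat-conducting fluids assumes that the numerical solutions are uniformly bounded.

On the continuous side, the theory of Lions \cite{L} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} gives weak solutions for $\gamma>N/2$. Two recent preprints go further for $N=3$. Hong, Peng and Zhu \cite{HPZ} reach $\gamma>4/3$ on the torus, and remark that their proof extends to smooth bounded domains. Liu and Zhang \cite{LZ} reach $\gamma>9/8$ on $\R^3$.

We add to the method of \cite{KK1} the upwind discretization of inertia from \cite{K}, and nothing else. We prove convergence to a weak solution whenever
\begin{equation}\label{range}
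\gamma>1\quad(N=2),\qquad\qquad\gamma\ge\tfrac54\quad(N=3).
\end{equation}
For $5/4\le\gamma\le4/3$, even the resulting existence theorem on a bounded three-dimensional domain appears to be new.

Three difficulties have to be overcome.

The first is to bound the pressure. Following Serre \cite{Se} and especially \cite{HPZ}, we test the momentum equation with a monotone transport map whose derivative is capped. In \cite{HPZ} all of the mass is transported to a uniform density. We move mass only as needed to respect a large density ceiling, as in the projection studied in \cite{DMSV}, and we let the exterior of a ball act as a reservoir, as in \cite{FG}. The test field is then supported in a small set. This raises the gain of integrability in three dimensions from $1/6$ to $\gamma/(3\gamma+1)$.

The second is that numerical diffusion perturbs this estimate, so that it gives little information on the highest densities. We compensate by using the numerical dissipation to show that fast-moving mass carries little kinetic energy.

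The third is that the renormalized upwind scheme contains a defect which is bounded only in $L^1$. It cannot be passed through the usual effective viscous flux argument. We replace the truncated density by the solution of a linear relaxation equation along the discrete flow, a variant of the time regularization of Landes \cite{La}.

Two questions remain open. We do not reach $1<\gamma<5/4$ in three dimensions. Also, in case (S) with $N=3$, our test functions must vanish on those edges of $\Om$ whose dihedral angle is not a right angle.

Section \ref{s:prelim} collects notation and known facts, and Section \ref{s:method} contains the method and the main theorem. We solve the discrete equations in Section \ref{s:exist}, derive the estimates in Section \ref{s:est}, and pass to the limit in Section \ref{s:conv}. Two constructions are deferred to the appendices.

\section{Preliminary material}\label{s:prelim}

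\subsection{Notation and two results from analysis}
We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $h$. Unless stated otherwise, $\int$ and $\iint$ denote integration over $\Om$ and $\Om_T$, and $\|\cdot\|_r$ is the spatial $L^r$ norm. Overbars denote weak limits. We put
\[
P(z)=\frac{az^\gamma}{\gamma-1},\qquad\beta=\min\{\gamma,\tfrac54\},\qquad 2_*=\frac{2N}{N+2}.
\]
A \emph{Sobolev exponent} is a number $s\in[2,6]$ if $N=3$, or $s\in[2,\infty)$ if $N=2$. Given a function $B$, we set $b(z)=zB'(z)-B(z)$. On $\R^N$ we use the operators $\cA=D\Delta^{-1}$ and $\cR_{ij}=\partial_i\partial_j\Delta^{-1}$.

\begin{lemma}[\cite{FNP,F}]\label{l:comm}
If $y_n\weak y$ in $L^r(\R^N)$ and $z_n\weak z$ in $L^s(\R^N)$, where $1/r+1/s<1$ and $r,s<\infty$, then $y_n\cR_{ij}z_n-z_n\cR_{ij}y_n\to y\cR_{ij}z-z\cR_{ij}y$ in distributions.
\end{lemma}

\begin{lemma}\label{l:DL}
Let $q_t+\Div(qu)=g+\pi$ in $(-\infty,T)\times\R^N$, where $q\in L^\infty$, $u\in L^2_tH^1_x$, $g\in L^1$, and $\pi$ is a finite measure. Then, for $B\in C^1$,
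\[
B(q)_t+\Div(B(q)u)+b(q)\Div u-B'(q)g
\]
is a measure of total variation at most $\|B'\|_\infty\|\pi\|$.
\end{lemma}

\begin{proof}
Mollify in $x$, then on a much finer scale in $t$, and apply the chain rule. The commutator tends to zero in $L^1_{\rm loc}$ by \cite[Lemma II.1]{DL}, and mollification does not increase $\|\pi\|$.
\end{proof}

\subsection{Weak and renormalized solutions}
A field $\phi\in W^{1,1}(\Om)$ is \emph{admissible} if $\phi\cdot\nu=0$ on $\partial\Om$ in case (S), or $\phi=0$ on $\partial\Om$ in case (D). In case (D), put $\Sigma=\partial\Om$. In case (S), let $\Sigma$ be the set of points that lie in two non-orthogonal closed facets of $\Om$.

\begin{definition}\label{d:weak}
Let $0\le\vr\in L^\infty(0,T;L^\gamma)$, and let $u\in L^2(0,T;H^1)$ be admissible for a.e.\ $t$. The pair $(\vr,u)$ is a \emph{weak solution} if the following hold.
\begin{enumerate}
\item For $B(z)=z$ and for every $B\in C^1[0,\infty)$ that is constant for large $z$,
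\[
\iint B(\vr)(\varphi_t+u\cdot D\varphi)-b(\vr)\Div u\,\varphi=-\int B(\vr_0)\varphi(0)
\]
for all $\varphi\in C_c^\infty([0,T)\times\ov\Om)$.
\item For all admissible $\phi\in C_c^\infty([0,T)\times\ov\Om)$ that vanish on $\Sigma$,
\begin{multline*}
\iint\vr u\cdot\phi_t+\vr u\otimes u:D\phi+[p(\vr)-(\mu+\lambda)\Div u]\Div\phi\\
-\mu\Curl u\cdot\Curl\phi+f\cdot\phi=-\int m_0\cdot\phi(0).
\end{multline*}
\item For a.e.\ $t$,
\begin{multline*}
\int\Bigl(\tfrac12\vr|u|^2+P(\vr)\Bigr)(t)+\int_0^t\!\!\int\mu|\Curl u|^2+(\mu+\lambda)|\Div u|^2\\
\le\int\frac{|m_0|^2}{2\vr_0}+P(\vr_0)+\int_0^t\!\!\int f\cdot u.
\end{multline*}
\end{enumerate}
\end{definition}

The condition on $\Sigma$ in (2) is automatic in case (D), in two dimensions, and for rectangular boxes.

\subsection{Finite element spaces}
Let $E_h$ be a shape regular, quasi-uniform family of simplicial meshes of $\Om$, with maximal diameter $h$. We use three spaces.
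\begin{itemize}
\item $Q_h$ is the space of piecewise constants.
\item $V_h$ is the lowest order div-conforming N\'ed\'elec (Raviart--Thomas) space with zero normal trace.
\item $W_h$ is the lowest order curl-conforming N\'ed\'elec space, or the continuous piecewise linears if $N=2$. Its boundary degrees of freedom vanish in case (S). In case (D) they are left free, as in \cite{AFG}.
\end{itemize}
The canonical interpolants $\Pi^Q,\Pi^V,\Pi^W$ satisfy
\begin{equation}\label{interp}
\Div\Pi^V\phi=\Pi^Q\Div\phi,\qquad\|\phi-\Pi^V\phi\|_{L^r(E)}\lesssim h\|D\phi\|_{L^r(E)}\quad(r\ge1).
\end{equation}
For $u_h\in V_h$ we write $\uh_h=\Pi^Qu_h$. On an element $E$ with barycenter $x_E$,
\begin{equation}\label{RT}
u_h=\uh_h+\tfrac1N(\Div u_h)(x-x_E).
\end{equation}
We use inverse inequalities freely. The next lemma is proved in Appendix \ref{a:lift}.

\begin{lemma}\label{l:lift}
Let $h$ be small. Suppose that $u_h\in V_h$ and $w_h\in W_h$ satisfy
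\begin{equation}\label{vort}
\int w_h\cdot\eta_h=\int u_h\cdot\Curl\eta_h\qquad\text{for all }\eta_h\in W_h,
\end{equation}
and put $A=\|\Div u_h\|_2+\|w_h\|_2$. Then there is $U_h\in H^1(\R^N)$ with
\[
\|U_h\|_{H^1(\R^N)}\lesssim A,\qquad\|u_h-U_h\|_{L^2(\Om)}\lesssim hA.
\]
In case (S), $U_h\cdot\nu=0$ on $\partial\Om$. In case (D), $\|U_h\|_{L^2(\R^N\setminus\Om)}\lesssim hA$. Moreover, $\|u_h\|_s\lesssim A$ for every Sobolev exponent $s$.
\end{lemma}

\section{Numerical method and main result}\label{s:method}

Let $t^n=n\Dt$ for $0\le n\le T/\Dt$, where $h\lesssim\Dt\lesssim h$. A sequence $q^n$ is identified with the function equal to $q^n$ on $(t^{n-1},t^n]$. On that interval we write $q^\flat=q^{n-1}$, and $\wt q$ denotes the piecewise linear interpolant in time. Thus $\partial_t\wt q=(q-q^\flat)/\Dt$.

Given $u_h\in V_h$ and $q\in Q_h$, the \emph{upwind flux} $F(q)\in V_h$ is defined on each interior face by
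\[
F(q)\cdot\nu=q_-\max\{u_h\cdot\nu,0\}+q_+\min\{u_h\cdot\nu,0\},
\]
where $\nu$ points from the $-$ side to the $+$ side. On vectors, $F$ acts componentwise.

\begin{definition}[Numerical method]\label{d:scheme}
Put $\vr_h^0=\Pi^Q\vr_0+h$, $m_h^0=\Pi^Qm_0$ and $\uh_h^0=m_h^0/\vr_h^0$. Let $f_h$ be the average of $f$ over each space-time cell. For $n\ge1$, find $(\vr_h^n,w_h^n,u_h^n)\in Q_h\times W_h\times V_h$ satisfying \eqref{vort},
\begin{equation}\label{dcont}
\partial_t\wt\vr_h+\Div F(\vr_h)=0,
\end{equation}
and, for all $v_h\in V_h$,
\begin{equation}\label{dmom}
\int(I_h+\mu\Curl w_h)\cdot v_h+[(\mu+\lambda)\Div u_h-p(\vr_h)]\Div v_h=\int f_h\cdot v_h,
\end{equation}
where $m_h=\vr_h\uh_h$ and $I_h=\partial_t\wt m_h+\Div F(m_h)$.
\end{definition}

If $I_h$ is deleted, this is the method of \cite{KK1} in case (S).

\begin{theorem}[Convergence]\label{main}
Assume \eqref{data}, \eqref{range}, and either (S) or (D). For small $h$, the method has a solution with $\vr_h>0$. Every sequence of numerical solutions with $h\to0$ has a subsequence along which
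\begin{gather*}
\vr_h\to\vr\quad\text{a.e.\ and in }L^1(\Om_T),\qquad m_h\weak\vr u\quad\text{in }L^1(\Om_T),\\
(u_h,\Div u_h,w_h)\weak(u,\Div u,\Curl u)\quad\text{in }L^2(\Om_T),
\end{gather*}
where $(\vr,u)$ is a weak solution in the sense of Definition \ref{d:weak}. In addition, $p(\vr_h)\to p(\vr)$ and $m_h\otimes\uh_h\weak\vr u\otimes u$ in $L^1((0,T)\times K)$ for each compact $K\subset\ov\Om\setminus\Sigma$.
\end{theorem}

The proof occupies Sections \ref{s:exist}--\ref{s:conv}. In Sections \ref{s:exist} and \ref{s:est} we drop the subscript $h$ from the numerical solution, and we write $J=F(\vr)$.

\section{The numerical method is well defined}\label{s:exist}

The \emph{predecessors} of an element $E$ at level $n$ are the following:
\begin{itemize}
\item the element $E$ at level $n-1$, with weight $\omega=1/\Dt$;
\item each neighbor at level $n$ across a face $\Gamma$ on which $u$ points into $E$, with weight $\omega=|\Gamma||u\cdot\nu|/|E|$.
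\end{itemize}
For a piecewise constant $q$, let $q'$ be its value at a predecessor. We write $\sum$ for the sum over all predecessors, and $\sum_x$ for the sum over those of the second kind. By the divergence theorem,
\begin{equation}\label{L}
\partial_t\wt q+\Div F(q)=\cL q+q\Div u,\qquad\text{where }\cL q=\sum\omega(q-q').
\end{equation}
Hence \eqref{dcont} says that $\cL\vr=-\vr\Div u$. For differentiable $B$ we have the identity
\begin{equation}\label{chain}
\cL B(q)=B'(q)\cL q-\cD_B(q),
\end{equation}
where $\cD_B(q)=\sum\omega[B(q')-B(q)-B'(q)(q'-q)]$. Consequently, \eqref{dcont} implies
\begin{gather}
\partial_t\wt{B(\vr)}+\Div F(B(\vr))+b(\vr)\Div u+\cD_B(\vr)=0,\label{ren}\\
\partial_t\wt{\vr q}+\Div F(\vr q)=\sum\omega\vr'(q-q').\label{prod}
\end{gather}
In particular, $I=\sum\omega\vr'(\uh-\uh')$. Let $\mathcal E=\int\frac12\vr|\uh|^2+P(\vr)$. Taking $B=P$ and $q=\frac12|\uh|^2$ gives
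\begin{equation}\label{energy}
\int I\cdot u-p(\vr)\Div u=\frac{\mathcal E-\mathcal E^\flat}{\Dt}+\int\cD_P(\vr)+\frac12\sum\omega\vr'|\uh-\uh'|^2.
\end{equation}

\begin{lemma}
For small $h$, the discrete problem has a solution, and every solution has $\vr>0$.
\end{lemma}

\begin{proof}
Let the previous level be given, with $\vr^\flat>0$, and fix $u\in V_h$. After integration over the elements, \eqref{dcont} is a linear system with nonpositive off-diagonal entries and positive column sums. It therefore has a unique solution, which is positive and depends continuously on $u$.

Define $w$ by \eqref{vort}, and let $\mathcal F(u)\in V_h$ represent the residual of \eqref{dmom}. By \eqref{energy} and \eqref{vort},
\[
\int\mathcal F(u)\cdot u\ge\mu\|w\|_2^2+(\mu+\lambda)\|\Div u\|_2^2-\|f_h\|_2\|u\|_2-\mathcal E^\flat/\Dt.
\]
By Lemma \ref{l:lift}, this is positive when $\|u\|_2$ is large. Brouwer's theorem then gives a zero of $\mathcal F$.
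\end{proof}

\section{Basic estimates}\label{s:est}

\subsection{Stability and consistency}
We measure the numerical dissipation by
\[
\cD=\sum\omega\bigl[(\vr+\vr')^{\beta-2}(\vr-\vr')^2+\vr'|\uh-\uh'|^2\bigr].
\]

\begin{lemma}\label{l:stab}
We have
\[
\sup_t\int\vr^\gamma+(\vr+\vr^\flat)|\uh|^2\lesssim1,\qquad\iint|w|^2+|\Div u|^2+\cD\lesssim1.
\]
Hence $m$ is bounded in $L^\infty_tL^{2\gamma/(\gamma+1)}_x$, and $u$ is bounded in $L^2_tL^s_x$ for each Sobolev exponent $s$.
\end{lemma}

\begin{proof}
Take $v_h=u$ in \eqref{dmom}, use \eqref{energy} and Lemma \ref{l:lift}, and sum over $n$. The initial energy is bounded by Jensen's inequality. This bounds $\mathcal E$, the viscous terms, and the last two terms of \eqref{energy}.

If $B(z)=z^r$ with $r>1$, then by homogeneity $\cD_B(\vr)$ is comparable to $\sum\omega(\vr+\vr')^{r-2}(\vr-\vr')^2$. So $\cD_P$ controls the density terms of $\cD$ for which $\vr+\vr'\ge1$. For the others, integrate \eqref{ren} with the convex $C^1$ function that equals $z^\beta$ on $[0,1]$ and is affine on $[1,\infty)$; the corresponding $b$ is bounded. Finally, $\vr^\flat|\uh|^2\le2\vr^\flat|\uh^\flat|^2+2\Dt\,\cD$.
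\end{proof}

Define the piecewise constant functions
\[
\delta q=h\sum\omega|q-q'|,\qquad R=(1+|\uh|)\,\delta\vr+h\sum\omega\vr'|\uh-\uh'|.
\]

\begin{lemma}\label{l:R}
The following pointwise bounds hold:
\begin{gather}
|F(q)-qu|+|\wt q-q|+h|\cL q|\lesssim\delta q,\qquad\vr|u-\uh|\lesssim\delta\vr,\label{p1}\\
(1+|\uh|)|J-m|+|F(m)-m\otimes\uh|+|\wt m-m|+h|I|\lesssim R,\label{p2}\\
|J|+h\sum\omega\vr'\lesssim\vr|\uh|+\vr+\vr^\flat.\label{p3}
\end{gather}
Moreover, $\iint R\lesssim h^{1/2}$.
\end{lemma}

\begin{proof}
On $E$, the Raviart--Thomas field $F(q)-qu$ has normal component $(q'-q)u\cdot\nu$ on the inflow faces and zero on the others. This gives the first part of \eqref{p1}. The second part follows from \eqref{RT} and $\vr\Div u=-\cL\vr$. Since $\delta m\le R$, we obtain \eqref{p2}.

For \eqref{p3} it suffices to bound $\max_E|J|$, which is at most $Ch^{1-N}$ times the sum of the mass inflow and outflow of $E$. These two quantities differ by $|E||\vr-\vr^\flat|/\Dt$, so we are done if either vanishes. Otherwise $u\cdot\nu$ takes both signs on $\partial E$. Since $(x-x_E)\cdot\nu\gtrsim h$ on every face, \eqref{RT} then forces $h|\Div u|\lesssim|\uh|$. The outflow is therefore at most $Ch^{N-1}\vr|\uh|$, and \eqref{p3} follows.

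By Cauchy--Schwarz and \eqref{p3}, the second term of $R$ has integral $O(h^{1/2})$. For the first term, let $*$ mark whichever of an element and its predecessor has the larger density. Then
\[
(1+|\uh|)|\vr-\vr'|\le(1+|\uh_*|)|\vr-\vr'|+\vr'|\uh-\uh'|.
\]
By Cauchy--Schwarz again, it remains to bound $\iint\sum h\omega\,\vr_*^{2-\beta}(1+|\uh_*|)^2$. Put $M=1+\max_E|u|$. Then $h\omega\lesssim M$, evaluated on either of the two elements. At each level $n\ge1$, H\"older's inequality gives
\[
\int\vr^{2-\beta}(1+|\uh|)^2M\le\Bigl(\int\vr(1+|\uh|)^2\Bigr)^{2-\beta}\|M\|_s^{2\beta-1},\qquad s=\frac{2\beta-1}{\beta-1}.
\]
Here $s$ is a Sobolev exponent and $2\beta-1\le2$, so the time integral is bounded. Level $0$ contributes $O(h^{2-\beta})$, because $\vr^0\ge h$.
\end{proof}

Let $G=p(\vr)-(\mu+\lambda)\Div u$ be the effective viscous flux, and put $S=h|\Curl w|+h|f_h|$.

\begin{lemma}[Consistency]\label{l:cons}
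For every admissible $\phi$,
\begin{equation}\label{cons}
\Bigl|\int(\partial_t\wt m-f_h)\cdot\phi-m\otimes\uh:D\phi+\mu w\cdot\Curl\phi-G\Div\phi\Bigr|\lesssim\int(R+S)|D\phi|.
\end{equation}
The function $S$ is bounded in $L^2(\Om_T)$, and $R+S\to0$ in $L^r(\Om_T)$ for some $r>1$.
\end{lemma}

\begin{proof}
To obtain \eqref{cons}, take $v_h=\Pi^V\phi$ and use \eqref{interp} and \eqref{p2}. Inverse inequalities give the bound on $S$, and also $R\to0$ in $L^r$ for $r$ close to $1$. It remains to show that $h\Curl w\to0$ in $L^1$.

Fix $L,\ell\ge1$. At each time level, let $Z$ be the union of $\partial\Om$ and the elements on which $\max|w|>L$. Put
\[
\chi=\min\{1,\dist(\cdot,Z)/(\ell h)\},\qquad\eta=\Pi^W(\chi w).
\]
Then $\Curl\eta\in V_h$, and on each element
\[
h|\Curl\eta|\lesssim L,\qquad h|\Curl\eta-\chi\Curl w|\lesssim\ell^{-1}\max_E|w|.
\]
Testing \eqref{dmom} with the divergence-free field $h^2\Curl\eta$ gives
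\[
\iint\chi h^2|\Curl w|^2\lesssim\ell^{-1}+Lh^{1/2}.
\]
The set $\{\chi<1\}\subset\Om_T$ has measure $O(\ell^NL^{-2}+\ell h)$. Therefore
\[
\limsup_{h\to0}\iint h|\Curl w|\lesssim\ell^{-1/2}+\ell^{N/2}L^{-1}.
\]
Let $L\to\infty$, and then $\ell\to\infty$.
\end{proof}

\subsection{Fast-moving mass and the error in time}
Put
\[
\Theta(t)=1+\int\bigl(|w|^2+|\Div u|^2+|f_h|^2+\cD+h^{-1/2}R\bigr).
\]
Then $\int_0^T\Theta\lesssim1$. Since $\Theta$ is constant on each time step, also $\Theta\lesssim h^{-1}$. In what follows, $\epsilon>0$ is arbitrarily small and the constants may depend on it.

\begin{lemma}\label{l:fast}
Let $N=3$ and $L\ge1$. At each level $n\ge1$,
\[
\cK(L):=\int_{\{|\uh|>L\}}\vr|\uh|^2\lesssim h^{-\epsilon}\bigl(h^{-1/2}L^{-5/2}\Theta^{15/8}+h^{1/2}\Theta\bigr).
\]
\end{lemma}

\begin{proof}
Since $|\uh|\lesssim h^{-1}$, only $O(|\log h|)$ dyadic ranges of $|\uh|$ occur. It is thus enough to estimate the integral over
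\[
\{L\le|\uh|\le2L,\ \uh\cdot e\ge|\uh|/2\},
\]
where $\pm e$ is a coordinate vector. Choose a smooth function $0\le\psi_0\le1$, supported in $\{\frac12<|y|<3,\ y\cdot e>0\}$ and independent of $L$, such that $\psi=\psi_0(\uh/L)$ equals $1$ on this set.

\emph{Step 1: the flux of fast mass.} By \eqref{p1} and \eqref{prod},
\[
|F(\vr\psi)-\vr\psi\uh|\lesssim R/L,\qquad\Div F(\vr\psi)=-\psi\,\partial_t\wt\vr+{\sum}_x\omega\vr'(\psi-\psi').
\]
The set $H=\{|\uh|>L/2\}$ satisfies $\int_H(\vr+\vr^\flat)\lesssim L^{-2}$ and $|H|\lesssim L^{-6}\Theta^3$. Hence
\[
\int\psi|\partial_t\wt\vr|\lesssim h^{-1/2}\Theta^{1/2}\Bigl(\int_H(\vr+\vr^\flat)^{3/4}\Bigr)^{1/2}\lesssim h^{-1/2}L^{-3/2}\Theta^{7/8}.
\]
A face with $\psi\ne\psi'$ belongs to an element of $H$, and $h\omega\vr'\lesssim|J\cdot\nu|$ on that face. So \eqref{p3} gives $\int\sum_xh\omega\vr'1_{\psi\ne\psi'}\lesssim L^{-1}$. Also $|\psi-\psi'|\lesssim|\uh-\uh'|/L$. By Cauchy--Schwarz we conclude that
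\begin{equation}\label{divF}
\|\Div F(\vr\psi)\|_1\lesssim h^{-1/2}L^{-3/2}\Theta^{7/8}.
\end{equation}

\emph{Step 2: the projection of $H$ is short.} Let $Z_j$ be the slab $\{jh\le x\cdot e<(j+1)h\}$, and let $Z_j^*$ be its union with the two adjacent slabs. Suppose that $E$ meets $Z_j$. The embedding $H^1(\R^2)\subset L^s(\R^2)$, applied on the planes orthogonal to $e$, gives for $2\le s<\infty$
\[
\bigl|\uh|_E\bigr|\lesssim h^{-1/2-2/s}\|U_h\|_{H^1(Z_j^*)}+h^{-3/2}\|u-U_h\|_{L^2(Z_j^*\cap\Om)}.
\]
Square this, multiply by $h$, sum over $j$, and use Lemma \ref{l:lift}. It follows that the set $A=\{x\cdot e:x\in H\}$ has length $|A|\lesssim h^{-4/s}L^{-2}\Theta$.

\emph{Step 3.} The flux of $F(\vr\psi)$ through a plane orthogonal to $e$ is at most $\|\Div F(\vr\psi)\|_1$. Integrating over the planes $x\cdot e\in A$, we find
\[
L\int\vr\psi\,\uh\cdot e\lesssim L|A|\,\|\Div F(\vr\psi)\|_1+\int R.
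\]
Now insert \eqref{divF} and take $s$ large.
\end{proof}

\begin{lemma}\label{l:time}
The function $X=\dfrac{(\vr-\vr^\flat)^2}{\vr+\vr^\flat}|\uh|^2$ satisfies $\iint X\lesssim h^{8/25-\epsilon}$.
\end{lemma}

\begin{proof}
We have $\int X\lesssim1$ by Lemma \ref{l:stab}, and $X\le(\Dt\,\cD)^{1/\beta}|\uh|^2$ by the definition of $\cD$. If $N=2$, then
\[
\int X\lesssim\min\{1,h^{1/\beta}\Theta^{1+1/\beta}\}\le h^{1/(1+\beta)}\Theta\le h^{4/9}\Theta.
\]

Let $N=3$. The first time step contributes $O(h)$. For the other steps, put $\Theta_1=\Theta+\Theta^\flat$. H\"older's inequality gives
\[
\int_{\{|\uh|\le2L\}}X\lesssim(h\Theta)^{4/5}\Bigl(L^4\int|\uh|^6\Bigr)^{1/5}\lesssim(hL)^{4/5}\Theta^{7/5}.
\]
Distinguishing the cases $|\uh^\flat|>L$ and $|\uh^\flat|\le L$, we also find
\[
\int_{\{|\uh|>2L\}}X\lesssim\cK(L)+\cK^\flat(L)+h\Theta.
\]
Choose $L=h^{-13/33}\Theta_1^{19/132}$ and apply Lemma \ref{l:fast}. The result is
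\[
\int X\lesssim\min\{1,h^{16/33-\epsilon}\Theta_1^{50/33}\}\le h^{8/25-\epsilon}\Theta_1.\qedhere
\]
\end{proof}

\subsection{Higher integrability of the pressure and the momentum}
The following test field is constructed in Appendix \ref{a:field}.

\begin{lemma}\label{l:field}
Let $B_0\Subset B_1\Subset O$, where $B_0,B_1$ are concentric open balls and $O\subset\R^N$ is bounded and open. Let $\sigma\in C([0,T];L^1)$ and $J$ be bounded and vanish outside $O$. Assume that
\[
\sigma_t+\Div J=0\text{ in }(0,T)\times\R^N,\qquad\sigma\ge1\text{ on }O,\qquad\|\sigma(t)\|_\gamma\le C_0.
\]
There is a constant $C$, depending only on $C_0,\gamma,B_0,B_1$, with the following property. For each $\Lambda\ge C$ there is a map $Y(t,x)$, Lipschitz in $x$ and Lipschitz from $[0,T]$ to $L^2(O)$, such that:
\begin{enumerate}
\item[(i)] $Y=x$ outside $B_1$, the matrix $DY$ is symmetric with $0\le DY\le\Lambda$, and $\|Y-x\|_\infty+\|D(Y-x)\|_2\le C$;
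\item[(ii)] $\Div Y\ge\Lambda/2$ a.e.\ on $B_0\cap\{\sigma>2^N\Lambda^{N+1/\gamma}\}$;
\item[(iii)] for a.e.\ $t$ and every vector field $M\in L^2(O)$,
\[
\int_OM\cdot\Bigl(\partial_tY+DY\frac J\sigma\Bigr)\ge-\frac\Lambda4\int_O\frac{|M-J|^2}\sigma.
\]
\end{enumerate}
\end{lemma}

Fix a point of $\ov\Om\setminus\Sigma$ and take it as the origin. If it lies in $\Om$, put $O=\Om$. Otherwise we are in case (S), and the facets through the origin are mutually orthogonal. The reflections in these facets generate a finite group, and the images of $\Om$ under the group are disjoint. We then let $O$ be the interior of the union of their closures, and extend the mesh and the discrete fields by reflection.

Choose small balls $B_0\Subset B_1\Subset O$ centered at the origin. If $\phi$ is supported in $\ov B_1$, then the sum of $\mathsf R^{-1}\phi\circ\mathsf R$ over the group is admissible. Testing with this sum amounts to testing the extended equations with $\phi$. In the next two proofs, integrals are taken over $O$. We set
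\[
\theta=\frac{\gamma}{N\gamma+1},\qquad\alpha=\frac{31}{100}<\frac8{25}.
\]

\begin{lemma}[Pressure]\label{l:press}
For all $k\ge1$,
\[
\int_0^T\!\!\int_{B_0\cap\{\vr>k\}}p(\vr)\lesssim k^{-\theta}+h^\alpha.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:field} with $\sigma=(1+\wt\vr)1_O$, and use $\phi=Y-x$ in \eqref{cons}. Integrate by parts in time. By (i), Lemma \ref{l:stab} and the $L^2$ bound on $S$,
\begin{equation}\label{virial}
\iint p(\vr)\Div Y+\iint\bigl(\wt m\cdot\partial_tY+m\otimes\uh:DY\bigr)\le C(1+\Lambda h^{1/2}).
\end{equation}
Put $e_1=\wt m-\wt\vr\,\uh$ and $e_2=J-m$. Since $0\le DY\le\Lambda$ and $\wt\vr\le\sigma$,
\[
\wt m\cdot DY\frac J\sigma\le m\otimes\uh:DY+\Lambda\Bigl(|\uh||e_2|+\frac{|e_1||J|}\sigma\Bigr).
\]
By (iii) with $M=\wt m$, the second integral in \eqref{virial} is at least $-\Lambda\mathcal J$, where
\[
\mathcal J=\iint|\uh||e_2|+\frac{|e_1||J|}\sigma+\frac{|\wt m-J|^2}\sigma.
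\]

We claim that $\mathcal J\lesssim h^\alpha$. First, $e_1=\frac{t^n-t}{\Dt}\vr^\flat(\uh^\flat-\uh)$, so $|e_1|^2/\sigma\le\Dt\,\cD$. Next, since $\vr\lesssim h^{-N}$, the average of $1/\sigma$ over a time step is at most $C|\log h|/(\vr+\vr^\flat)$. By \eqref{p2} and \eqref{p3},
\[
\frac{|J|^2}{\vr+\vr^\flat}\lesssim\vr|\uh|^2+\vr+\vr^\flat,\qquad\frac{|e_2|^2}{\vr+\vr^\flat}\lesssim(1+|\uh|)|e_2|\lesssim R.
\]
Finally, $|\wt m-J|\le|e_1|+|e_2|+|\vr-\vr^\flat||\uh|$. Hence $\mathcal J\lesssim|\log h|\bigl(h^{1/2}+\iint X\bigr)$, and Lemma \ref{l:time} proves the claim.

We have shown that $\iint p(\vr)\Div Y\lesssim1+\Lambda h^\alpha$. For large $k$, define $\Lambda$ by $k=2^{N+1}\Lambda^{1/\theta}$. Where $\vr>k$, we have $\sigma>k/2$ during the second half of the time step. The assertion now follows from (ii) and $\Div Y\ge0$. For bounded $k$ it follows from Lemma \ref{l:stab}.
\end{proof}

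\begin{lemma}[Momentum]\label{l:mom}
There are $r_1>2$ and $r_2>2_*$ such that $m$ is bounded in $L^{r_1}(0,T;L^{r_2}(K))$ for every compact $K\subset\ov\Om\setminus\Sigma$. Consequently, $m\otimes\uh$ is bounded in $L^r((0,T)\times K)$ for some $r>1$.
\end{lemma}

\begin{proof}
For $N=2$ this is contained in Lemma \ref{l:stab}. Let $N=3$, and put $k_h=h^{-\alpha/\theta}$.

\emph{Step 1: moderate densities.} Summing Lemma \ref{l:press} over dyadic $k\le k_h$ shows that $\vr1_{\vr\le k_h}$ is bounded in $L^s((0,T)\times B_0)$ for every $s<\gamma+\theta$. Since $\gamma+\theta\ge\frac54+\frac5{19}>\frac32$, we may take $s>\frac32$. Writing $m=\sqrt\vr\,(\sqrt\vr\,\uh)$, we see that $m1_{\vr\le k_h}$ is bounded in $L^{2s}_tL^{2s/(s+1)}(B_0)$. These exponents are as required.

It remains to treat the set $Z=B_0\cap\{\vr>k_h\}$. By Lemma \ref{l:press} we may enlarge $\Theta$, keeping its two bounds, so that
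\begin{equation}\label{e}
\int_Z\vr^{5/4}\le h^\alpha\Theta.
\end{equation}

\emph{Step 2: an improved inverse inequality.} We have $|I|^2\le\cD\sum\omega\vr'$, and \eqref{p3} gives $\|\sum\omega\vr'\|_{10/9}\lesssim h^{-1}$. Thus $\|I\|_{20/19}\lesssim h^{-1/2}\Theta^{1/2}$. By \eqref{interp} and the Sobolev and inverse inequalities, $\|\Pi^V\phi\|_{20}\lesssim\|\phi\|_{W^{1,60/23}}$. So \eqref{dmom} yields
\[
\Bigl|\int p(\vr)\Div\phi\Bigr|\lesssim h^{-1/2}\Theta^{1/2}\|\phi\|_{W^{1,60/23}}
\]
for $\phi$ supported in $B_1$. Take $\phi=\chi\cA g$, where $g$ is supported in $B_0$ and $\chi\in C_c^\infty(B_1)$ equals $1$ near $\ov B_0$. On the support of $D\chi$ we have $|\cA g|\lesssim\|g\|_1$. By duality,
\[
\|\vr^{5/4}\|_{L^{60/37}(B_0)}\lesssim h^{-1/2}\Theta^{1/2}.
\]
Interpolation with \eqref{e} gives
\begin{equation}\label{32}
\|\vr\|_{L^{3/2}(Z)}\lesssim\bigl[(h^\alpha\Theta)^{13/23}(h^{-1/2}\Theta^{1/2})^{10/23}\bigr]^{4/5}=h^{(52\alpha-20)/115}\,\Theta^{72/115}.
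\end{equation}

\emph{Step 3: splitting by speed.} Let $L=h^{-3/10}\Theta^{-1/4}$, which is at least $1$ for small $h$. Where $|\uh|\le L$, we have $|m|\le(\vr|\uh|^2)^{1/6}\vr^{5/6}L^{2/3}$. By \eqref{e},
\[
\|m\|^2_{L^{6/5}(Z\cap\{|\uh|\le L\})}\lesssim(h^\alpha\Theta L)^{4/3}=h^{1/75}\Theta.
\]
On the other hand, Lemmas \ref{l:stab} and \ref{l:fast} give
\[
\cK(L)\lesssim\min\{1,h^{1/4-\epsilon}\Theta^{5/2}\}\le h^{43/1150-\epsilon}\,\Theta^{43/115}.
\]
Since $(52\alpha-20)/115>-39/1150$, it follows from \eqref{32} that
\[
\|m\|^2_{L^{6/5}(Z\cap\{|\uh|>L\})}\le\|\vr\|_{L^{3/2}(Z)}\,\cK(L)\lesssim h^{4/1150-\epsilon}\,\Theta.
\]
Thus the norm of $m1_Z$ in $L^2_tL^{6/5}_x$ is bounded by a positive power of $h$. On a smaller ball, inverse inequalities in $t$ and $x$ allow both exponents to be raised slightly. We finish by covering $K$ with finitely many such balls.
\end{proof}

\section{Convergence}\label{s:conv}

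We restore the subscript $h$ and pass to subsequences without comment. The argument has three parts:
\begin{enumerate}
\item identification of all weak limits except that of the pressure;
\item weak continuity of the effective viscous flux, and strong convergence of the density;
\item conclusion for the velocity scheme.
\end{enumerate}

By Lemmas \ref{l:lift} and \ref{l:stab}, $U_h\weak u$ in $L^2_tH^1(\R^N)$, and $u$ is admissible. By interpolation, $\uh_h-U_h\to0$ in $L^2_tL^{c'}(\Om)$ for every $c>2_*$, where $c'$ is the conjugate exponent. Also $u_h\weak u$ and $\Div u_h\weak\Div u$ in $L^2(\Om_T)$. Testing \eqref{vort} with interpolants of smooth compactly supported fields shows that $w_h\weak\Curl u$.

For $\varphi\in C_c^\infty(\Om)$, the functions $\int\vr_h\varphi$ and $\int m_h\varphi$ have uniformly bounded variation in time, by \eqref{dcont} and \eqref{cons}. By Helly's theorem, $\vr_h(t)\weak\vr(t)$ in $L^\gamma$ and $m_h(t)\weak m(t)$ in $L^{2\gamma/(\gamma+1)}$ for every $t$. By Lemma \ref{l:press}, $p(\vr_h)$ and $G_h$ are equi-integrable on $(0,T)\times K$ for compact $K\subset\ov\Om\setminus\Sigma$. Their weak limits $\ov p$ and $\ov G$ belong to $L^1(\Om_T)$.

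\subsection{Density scheme and convective terms}

\begin{lemma}\label{l:prod}
Let $y_h$ be supported in a fixed compact subset of $\Om$ and bounded in $L^\infty_tL^1_x\cap L^2_tL^c_x$, where $c>2_*$. Suppose that $y_h(t)\to y(t)$ in distributions for a.e.\ $t$. Then $y_h\to y$ in $L^2_tH^{-1}(\R^N)$, and $\iint y_h\uh_h\to\iint yu$.
\end{lemma}

\begin{proof}
Dominated convergence gives $y_h\to y$ in $L^2_tH^{-2}_x$. On bounded sets, $L^c$ embeds compactly in $H^{-1}$, so Ehrling's inequality gives the first claim. For the second, replace $\uh_h$ by $U_h$.
\end{proof}

We apply this lemma to cutoffs of $\vr_h$, noting that $\gamma>2_*$, and then to cutoffs of $m_h$, using Lemma \ref{l:mom}. We obtain $m=\vr u$, and $m_h\otimes\uh_h\weak\vr u\otimes u$ in $L^1((0,T)\times K)$. By Lemma \ref{l:R}, the limit of \eqref{dcont} is Definition \ref{d:weak}(1) with $B(z)=z$.

By Lemma \ref{l:cons}, Definition \ref{d:weak}(2) holds with $\ov p$ in place of $p(\vr)$, for all admissible Lipschitz test functions that vanish near $\Sigma$ and near $t=T$. We call this the \emph{limit momentum equation}.

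\subsection{Strong convergence of the density}

\begin{lemma}\label{l:flux}
Let $q_h$ be piecewise constant, with $|q_h^0|+|q_h|+|\cL q_h|\lesssim1$ and $q_h\weak q$. Then $G_hq_h\weak\ov Gq$ in distributions on $\Om_T$.
\end{lemma}

\begin{proof}
By \eqref{L}, $\partial_t\wt q_h+\Div F(q_h)=g_h$, where $g_h\weak g$ in $L^2$. Integrating \eqref{chain} with $B(z)=z^2$ gives $\iint\sum\omega(q_h-q_h')^2\lesssim1$, and hence $\iint\delta q_h\lesssim h^{1/2}$. By \eqref{p1} and interpolation,
\begin{equation}\label{small}
\wt q_h-q_h\to0\ \text{ in }L^s(\Om_T),\ s<\infty,\qquad F(q_h)-q_h\uh_h\to0\ \text{ in }L^{r_1'}_tL^{r_2'}_x.
\end{equation}
As before, $q_h(t)\weak q(t)$ for a.e.\ $t$. Lemma \ref{l:prod} then shows that $q_t+\Div(qu)=g$.

Fix $\zeta\in C_c^\infty(\Om_T)$, and choose $\chi\in C_c^\infty(\Om)$ with $\chi\zeta=\zeta$. Put $\Phi_h=\cA(\chi\wt q_h)$ and $g_h^*=\chi g_h+D\chi\cdot F(q_h)$. Then
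\[
\partial_t\Phi_h=-\cR[\chi F(q_h)]+\cA g_h^*.
\]
So $\Phi_h$ is bounded in $L^\infty_tW^{1,s}(\Om)$ for all $s<\infty$, and $\partial_t\Phi_h$ is bounded in $L^2(\Om_T)$. It follows that $\Phi_h\to\Phi=\cA(\chi q)$ uniformly on $\Om_T$.

Use $\zeta\Phi_h$ in \eqref{cons} and integrate in time. The right-hand side tends to zero. Fix $c\in(2_*,r_2)$. By Lemmas \ref{l:R} and \ref{l:mom}, $\zeta(\wt m_h-m_h)\to0$ in $L^2_tL^c_x$. Together with \eqref{small} and the equi-integrability of $G_h$, this gives
\begin{equation}\label{fluxid}
\begin{split}
\iint\zeta G_hq_h={}&\sum_{i,j}\iint\uh_{h,j}\bigl(\chi q_h\cR_{ij}[\zeta m_{h,i}]-\zeta m_{h,i}\cR_{ij}[\chi q_h]\bigr)\\
&-\iint\zeta m_h\cdot\cA g_h^*+\iint H_h\cdot\Phi_h+o(1).
\end{split}
\end{equation}
Here $H_h$ is a linear combination of $m_h$, $m_h\otimes\uh_h$, $w_h$, $G_h$ and $f_h$, whose coefficients are $\zeta$ and its first derivatives.

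Each of the three terms converges to the same expression in the limit fields. For the first, use Lemma \ref{l:comm} at a.e.\ $t$, followed by Lemma \ref{l:prod}. In the second, $\zeta m_h$ converges strongly in $L^2_tH^{-1}_x$ and $\cA g_h^*$ converges weakly in $L^2_tH^1(\Om)$. In the third, $H_h$ converges weakly in $L^1$.

Finally, test the limit momentum equation with $\zeta$ times a space-time mollification of $\Phi$. The mollification can be removed, because $\Div\Phi$ is bounded, $D\Phi\in L^s$ for all $s<\infty$, and $\partial_t\Phi\in L^2_tL^{c'}(\Om)$. The resulting identity says that the limit of the right-hand side of \eqref{fluxid} equals $\iint\zeta\ov Gq$.
\end{proof}

Let $T_1$ be smooth and concave, with $T_1(z)=z$ for $z\le1$ and $T_1(z)=2$ for $z\ge3$. For $k\in\mathbb N$, put $T_k(z)=kT_1(z/k)$. Since $|T_k''(z)|\le Ck^{1-\beta}z^{\beta-2}$, Lemma \ref{l:stab} gives
\begin{equation}\label{defect}
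\iint|\cD_{T_k}(\vr_h)|\le Ck^{1-\beta}.
\end{equation}
Let $\tau_k$ be the weak limit of $T_k(\vr_h)$.

\begin{lemma}[Effective viscous flux]\label{l:evf}
For each $k$, $G_hT_k(\vr_h)\weak\ov G\tau_k$ in distributions on $\Om_T$.
\end{lemma}

\begin{proof}
For $\ell\ge1$, define $q_h$ by
\[
\cL q_h=\ell\,(T_k(\vr_h)-q_h),\qquad q_h^0=T_k(\vr_h^0).
\]
At each level this linear system is strictly diagonally dominant, and the maximum principle gives $0\le q_h\le2k$. So Lemma \ref{l:flux} applies for fixed $\ell$.

The difference $d=T_k(\vr_h)-q_h$ satisfies $\cL|d|\le\operatorname{sgn}(d)\cL d$. By \eqref{chain},
\[
\cL|d|+\ell|d|\le|\cL T_k(\vr_h)|\le3k|\Div u_h|+|\cD_{T_k}(\vr_h)|.
\]
Since $d^0=0$, \eqref{L} gives $\iint\cL|d|\ge-2k\iint|\Div u_h|$. Therefore $\iint|d|\le C_k/\ell$, uniformly in $h$. The same bound holds for the weak limit $\tau_k-q$. As $|d|\le2k$ and $G_h$ is locally equi-integrable, we may let $\ell\to\infty$.
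\end{proof}

The remaining step is the argument of \cite{FNP}, with the defect \eqref{defect} as one additional term.

\begin{lemma}\label{l:strong}
The limit satisfies Definition \ref{d:weak}(1), and $\vr_h\to\vr$ in $L^1(\Om_T)$.
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle$ denote integration in $z$ against the Young measure of $\vr_h$. For $z,y\ge0$,
\[
(p(z)-p(y))(T_k(z)-T_k(y))\ge a|T_k(z)-T_k(y)|^{\gamma+1}.
\]
Hence Lemma \ref{l:evf} and Jensen's inequality give, a.e.\ in $\Om_T$,
\begin{equation}\label{osc}
\frac a2\langle|T_k-\tau_k|^{\gamma+1}\rangle\le(\mu+\lambda)\bigl(\ov{T_k\Div u}-\tau_k\Div u\bigr).
\end{equation}
The integral of the right-hand side is at most $C(\iint\langle|T_k-\tau_k|^2\rangle)^{1/2}$. Thus
\begin{equation}\label{osc2}
\sup_k\iint\langle|T_k-\tau_k|^{\gamma+1}\rangle<\infty.
\end{equation}
Since $\tau_k\uparrow\vr$, Fatou's lemma shows that $\langle|z-\vr|\rangle\in L^2(\Om_T)$. This function dominates $|T_k(\vr)-\tau_k|$, so $T_k(\vr)-\tau_k\to0$ in $L^2(\Om_T)$.

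Next, let $h\to0$ in \eqref{ren} with $B=T_k$. By \eqref{p1}, Helly's theorem and Lemma \ref{l:prod}, we obtain
\[
\partial_t\tau_k+\Div(\tau_ku)=g_k+\pi_k,\qquad g_k=\ov{(T_k-\vr T_k')\Div u},\qquad\|\pi_k\|\le Ck^{1-\beta}.
\]
This holds in $(-\infty,T)\times\R^N$ if we extend $\tau_k$ and $g_k$ by zero outside $\Om$, and set $(\tau_k,u,g_k)=(T_k(\vr_0),0,0)$ for $t<0$.

Let $B\in C^1$ be constant on $[L,\infty)$, and let $k\ge2L$. If $z\ge k$ and $\tau_k\le L$, then $k\le T_k(z)\le2(T_k(z)-\tau_k)$. So \eqref{osc2} yields
\[
\iint|B'(\tau_k)g_k|\le C\Bigl(\iint_{\{\tau_k\le L\}}\langle T_k^21_{z\ge k}\rangle\Bigr)^{1/2}\le Ck^{(1-\gamma)/2}.
\]
Applying Lemma \ref{l:DL} and letting $k\to\infty$ proves Definition \ref{d:weak}(1).

Now let $L_k(z)=z\int_1^zT_k(y)y^{-2}\,dy$. This function is convex, is affine for large $z$, and satisfies $zL_k'-L_k=T_k$. Using $L_k(\cdot+\epsilon)$ in Definition \ref{d:weak}(1) and letting $\epsilon\to0$, we get
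\[
\int L_k(\vr(t))=\int L_k(\vr_0)-\int_0^t\!\!\int T_k(\vr)\Div u\qquad\text{for a.e.\ }t.
\]
By \eqref{ren}, the numerical solution satisfies the corresponding inequality ($\le$). We subtract, and use that the right-hand side of \eqref{osc} is nonnegative:
\[
\int\bigl(\langle L_k\rangle-L_k(\vr)\bigr)(t)\le\int_0^t\!\!\int(T_k(\vr)-\tau_k)\Div u.
\]
The right-hand side tends to zero as $k\to\infty$, and the integrand on the left is nonnegative. By Fatou's lemma, $\langle z\log z\rangle=\vr\log\vr$ a.e. The Young measure is therefore a Dirac mass.
\end{proof}

\subsection{Velocity scheme}

\begin{proof}[End of the proof of Theorem \ref{main}]
By Lemma \ref{l:strong} and equi-integrability, $p(\vr_h)\to p(\vr)$ in $L^1((0,T)\times K)$. Thus $\ov p=p(\vr)$. The energy inequality follows from \eqref{dmom} with $v_h=u_h$, from \eqref{energy}, and from weak lower semicontinuity. For the initial energy we use Jensen's inequality.

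It remains to allow a smooth admissible $\phi$ that vanishes on $\Sigma$, but not necessarily near it. The fields
\[
\phi\,\min\{1,(\dist(\cdot,\Sigma)/\epsilon-1)_+\}
\]
are allowed in the limit momentum equation. They are uniformly Lipschitz, and they converge to $\phi$ a.e.\ together with their first derivatives. Since $p(\vr)$ and $\vr|u|^2$ are integrable on $\Om_T$, dominated convergence gives Definition \ref{d:weak}(2).
\end{proof}

\appendix

\section{Lifting of discrete velocities}\label{a:lift}

We adapt the Hodge mapping argument; see \cite{HHX}. We use the $L^2$-bounded projections $\pi^W,\pi^V$ onto the N\'ed\'elec spaces \cite{CW,EG}, taken with boundary conditions in case (S) and without them in case (D). They satisfy $\Curl\pi^W=\pi^V\Curl$, and $\|v-\pi v\|_2\lesssim h\|Dv\|_2$ for $H^1$ fields with the relevant boundary condition. We also use that, on a convex domain, $\|v\|_{H^1}\lesssim\|\Div v\|_2+\|\Curl v\|_2$ if $v\cdot\nu=0$ or $v\times\nu=0$ \cite{ABDG}.

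\begin{proof}[Proof of Lemma \ref{l:lift}]
In case (S), we work on $\Om$ and let $\mathcal X$ be the space of divergence-free $H^1$ fields with zero tangential trace. In case (D), we extend $u_h$ and $w_h$ by zero and work on $\R^N$. There $\mathcal X$ is the space of divergence-free fields with gradient in $L^2$, modulo constants; note that $\int w_h=0$ by \eqref{vort}. If $N=2$, the elements of $\mathcal X$ are scalars and the divergence constraint is omitted.

Let $\eta\in\mathcal X$ solve
\[
\int\Curl\eta\cdot\Curl\xi=\int u_h\cdot\Curl\xi-w_h\cdot\xi\qquad\text{for all }\xi\in\mathcal X.
\]
Put $e=\Curl\eta$ and $U=u_h-e$. Then $\Div U=\Div u_h$, and $\Curl U$ is the divergence-free part of $w_h$ (or $w_h$ itself if $N=2$). In case (S), also $U\cdot\nu=0$. Hence $\|DU\|_2\lesssim A$.

On $\Om$, let $\xi=\eta-\pi^W\eta$. Then $\Curl\xi=e-\pi^Ve=\pi^VU-U$. The trace and inverse inequalities on the elements give
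\[
\|\xi\|_{L^2(\Om)}+h^{1/2}\|\xi\|_{L^2(\partial\Om)}\lesssim h\|e\|_2.
\]
Using \eqref{vort}, writing $u_h=e+U$, and integrating by parts, we find
\begin{align*}
\|e\|_2^2&=\int_\Om u_h\cdot\Curl\xi-w_h\cdot\xi\\
&\le\int_\Om e\cdot(\pi^VU-U)+(\Curl U-w_h)\cdot\xi+\int_{\partial\Om}|U||\xi\times\nu|.
\end{align*}
The volume integral is $O(hA\|e\|_2)$. In case (S) the boundary integral vanishes. In case (D) we have $U=-e$ outside $\Om$, so the exterior trace inequality gives $\|U\|^2_{L^2(\partial\Om)}\lesssim\|e\|_2(\|e\|_2+A)$. Thus, in both cases,
\[
\|e\|_2^2\lesssim hA\|e\|_2+h^{1/2}\|e\|_2^{3/2}(\|e\|_2+A)^{1/2}.
\]
For small $h$ this implies $\|e\|_2\lesssim hA$.

We take $U_h=U$, extended to $\R^N$ in case (S). Its $L^2$ norm is controlled by Poincar\'e's inequality. The $L^s$ bound on $u_h$ follows from the Sobolev inequality for $U$ and the inverse inequality for $u_h-\Pi^QU$.
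\end{proof}

\section{Construction of the test field}\label{a:field}

\begin{proof}[Proof of Lemma \ref{l:field}]
Let $\mathcal G$ be the set of functions $g\ge0$ on $\R^N$ that vanish outside $B_1$ and for which $g(y)+\frac12(1-\Lambda^{-1})|y|^2$ is convex. This set is convex. Its members are uniformly bounded and uniformly Lipschitz, so it is compact in the supremum norm.

For $g\in\mathcal G$, the function $\Psi=g+\frac12|\cdot|^2$ is $\Lambda^{-1}$-strongly convex. Hence the minimum
\[
H_g(x)=\min_y\bigl\{\tfrac12|x-y|^2+g(y)\bigr\}
\]
is attained at the single point $Y(x)=D\Psi^*(x)$, where $\Psi^*$ is the Legendre transform. The matrix $DY$ is symmetric, and $0\le DY\le\Lambda$.

Put $\kappa=\Lambda^{1/\gamma}$. For each $t$, choose $g\in\mathcal G$ to maximize $\int H_g\,\sigma(t)-\kappa\int g$, and let $Y$ be the associated map. Differentiating along segments in $\mathcal G$ gives
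\begin{equation}\label{VI}
\int(g_1-g)(Y(x))\,\sigma\,dx\le\kappa\int(g_1-g)\,dy\qquad\text{for all }g_1\in\mathcal G.
\end{equation}

\emph{Proof of (i).} Outside $A=\{g>0\}$ we have $Y(x)=x$. Take $g_1=(g-\epsilon)_+$ in \eqref{VI}, divide by $\epsilon$, and let $\epsilon\to0$. This gives $\kappa|A|\le\int_A\sigma$. By H\"older's inequality,
\[
|A|\le C_0^\gamma/\Lambda.
\]
Therefore $|Y(x)-x|\le\dist(x,\R^N\setminus A)\le C\Lambda^{-1/N}$. In particular, $Y(B_0)\subset B_1$ for large $\Lambda$. Since $\int\Div(Y-x)=0$, we have $\int_A\Div Y=N|A|$. Consequently,
\[
\int|D(Y-x)|^2\le\int_A(\Lambda\Div Y+N)=N(\Lambda+1)|A|\le C.
\]

\emph{Proof of (ii).} Let $x_0\in B_0$ be a Lebesgue point of $\sigma$ at which $Y$ is differentiable and $\Div Y(x_0)<\Lambda/2$. Put $y_0=Y(x_0)\in B_1$. For $x$ near $x_0$,
\[
\Psi^*(x)\le\Psi^*(x_0)+y_0\cdot(x-x_0)+\tfrac\Lambda3|x-x_0|^2.
\]
Consider the convex function
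\[
d(y)=\Psi(y)-\Psi(y_0)-x_0\cdot(y-y_0)-\tfrac1{2\Lambda}|y-y_0|^2.
\]
Use $\Psi(y)\ge x\cdot y-\Psi^*(x)$ with $x=x_0+\frac3{2\Lambda}(y-y_0)$. This gives $d(y)\ge|y-y_0|^2/(4\Lambda)$ in a neighborhood of $y_0$, which we may take inside $B_1$. By convexity, $\{d<\epsilon\}$ lies in this neighborhood for small $\epsilon$. Since $\max\{d,\epsilon\}$ is convex, $g_1=g+(\epsilon-d)_+$ belongs to $\mathcal G$.

Because $x\in\partial\Psi(Y(x))$, we also have
\[
d(Y(x))\le(x-x_0)\cdot(Y(x)-y_0)\le\Lambda|x-x_0|^2.
\]
Thus \eqref{VI} yields
\[
\int(\epsilon-\Lambda|x-x_0|^2)_+\,\sigma\,dx\le\kappa\int\Bigl(\epsilon-\frac{|y|^2}{4\Lambda}\Bigr)_+dy.
\]
Letting $\epsilon\to0$, we obtain $\sigma(x_0)\le\kappa(2\Lambda)^N$. This proves (ii).

\emph{Proof of (iii).} Subscripts now indicate times. Let $y=Y_t(x)$ and $\bar y=Y_s(\bar x)$. Adding the strong convexity inequalities for the two minimization problems gives
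\begin{equation}\label{mono}
(x-\bar x)\cdot(y-\bar y)\ge\Lambda^{-1}|y-\bar y|^2+(g_t-g_s)(y)+(g_s-g_t)(\bar y).
\end{equation}
The velocity $V=J/\sigma$ is bounded. By the superposition principle \cite[Theorem 8.2.1]{AGS}, there is a finite measure $\mathbb P$ on the integral curves $t\mapsto X_t$ of $V$ under which $X_t$ has distribution $\sigma(t)\,dx$ for every $t$.

Put $Z_t=Y_t(X_t)$, and integrate \eqref{mono} with $(x,\bar x)=(X_t,X_s)$. By \eqref{VI} at the two times, the last two terms make a nonnegative contribution. Hence
\begin{equation}\label{coco}
\int(X_s-X_t)\cdot(Z_s-Z_t)\,d\mathbb P\ge\Lambda^{-1}\int|Z_s-Z_t|^2\,d\mathbb P.
\end{equation}
Since $\sigma\ge1$ and $Y_t$ is $\Lambda$-Lipschitz, it follows that
\[
\|Y_s-Y_t\|_{L^2(O)}\le2\Lambda\|X_s-X_t\|_{L^2(\mathbb P)}.
\]
So $Y$ is Lipschitz in time with values in $L^2(O)$, and is therefore differentiable at a.e.\ $t$.

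Now write
\[
Z_s-Z_t=(Y_s-Y_t)(X_s)+\bigl[Y_t(X_s)-Y_t(X_t)\bigr],
\]
divide by $s-t$, and let $s\to t$. For a.e.\ $t$, the first quotient tends to $\partial_tY(t,X_t)$ in $L^2(\mathbb P)$. To see this, use that $\sigma$ is bounded and approximate $\partial_tY(t)$ in $L^2$ by continuous functions. The second quotient tends to $(DY\,V)(t,X_t)$, by Rademacher's theorem and dominated convergence. With $\dot Y=\partial_tY+DY\,V$, inequality \eqref{coco} becomes
\[
\int_OJ\cdot\dot Y\ge\Lambda^{-1}\int_O\sigma|\dot Y|^2.
\]
Adding $\int_O(M-J)\cdot\dot Y$ to both sides and applying Young's inequality proves (iii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{ABDG} C. Amrouche, C. Bernardi, M. Dauge and V. Girault, Vector potentials in three-dimensional non-smooth domains, \emph{Math. Methods Appl. Sci.} 21 (1998).
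\bibitem{AFG} D. N. Arnold, R. S. Falk and J. Gopalakrishnan, Mixed finite element approximation of the vector Laplacian with Dirichlet boundary conditions, \emph{Math. Models Methods Appl. Sci.} 22 (2012).
\bibitem{CW} S. H. Christiansen and R. Winther, Smoothed projections in finite element exterior calculus, \emph{Math. Comp.} 77 (2008).
\bibitem{DMSV} G. De Philippis, A. R. M\'esz\'aros, F. Santambrogio and B. Velichkov, BV estimates in optimal transportation and applications, \emph{Arch. Ration. Mech. Anal.} 219 (2016).
\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).
\bibitem{EG} A. Ern and J.-L. Guermond, \emph{Finite elements I}, Springer, 2021.
\bibitem{F} E. Feireisl, \emph{Dynamics of viscous compressible fluids}, Oxford University Press, 2004.
\bibitem{FL} E. Feireisl and M. Luk\'a\v{c}ov\'a-Medvid'ov\'a, Convergence of a mixed finite element--finite volume scheme for the isentropic Navier--Stokes system via dissipative measure-valued solutions, \emph{Found. Comput. Math.} 18 (2018).
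\bibitem{FLSY} E. Feireisl, M. Luk\'a\v{c}ov\'a-Medvid'ov\'a, B. She and Y. Yuan, Convergence of a finite volume method to weak solutions for the compressible Navier--Stokes--Fourier system, arXiv:2603.20758.
\bibitem{FNP} E. Feireisl, A. Novotn\'y and H. Petzeltov\'a, On the existence of globally defined weak solutions to the Navier--Stokes equations, \emph{J. Math. Fluid Mech.} 3 (2001).
\bibitem{FG} A. Figalli and N. Gigli, A new transportation distance between non-negative measures, with applications to gradients flows with Dirichlet boundary conditions, \emph{J. Math. Pures Appl.} 94 (2010).
\bibitem{GHMN} T. Gallou\"et, R. Herbin, D. Maltese and A. Novotn\'y, Error estimates for a numerical approximation to the compressible barotropic Navier--Stokes equations, \emph{IMA J. Numer. Anal.} 36 (2016).
\bibitem{HHX} J. He, K. Hu and J. Xu, Generalized Gaffney inequality and discrete compactness for discrete differential forms, arXiv:1804.03428.
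\bibitem{HPZ} G. Hong, H. Peng and C. Zhu, Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier--Stokes system on tori for $\gamma>4/3$, arXiv:2611.25843.
\bibitem{KK1} K. H. Karlsen and T. K. Karper, Convergence of a mixed method for a semi-stationary compressible Stokes system, \emph{Math. Comp.} 80 (2011); arXiv:0904.0722.
\bibitem{KK2} K. H. Karlsen and T. K. Karper, A convergent nonconforming finite element method for compressible Stokes flow, \emph{SIAM J. Numer. Anal.} 48 (2010).
\bibitem{KK3} K. H. Karlsen and T. K. Karper, A convergent mixed method for the Stokes approximation of viscous compressible flow, \emph{IMA J. Numer. Anal.} 32 (2012).
\bibitem{K} T. K. Karper, A convergent FEM-DG method for the compressible Navier--Stokes equations, \emph{Numer. Math.} 125 (2013).
\bibitem{La} R. Landes, On the existence of weak solutions for quasilinear parabolic initial-boundary value problems, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 89 (1981).
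\bibitem{L} P.-L. Lions, \emph{Mathematical topics in fluid mechanics, Vol. 2}, Oxford University Press, 1998.
\bibitem{LZ} Y. Liu and P. Zhang, Compactness from fractional momentum bounds and weak solutions of the compressible Navier--Stokes equations, arXiv:2611.27830.
\bibitem{PS} C. Perrin and K. Saleh, A convergent FV-FEM scheme for the stationary compressible Navier--Stokes equations, arXiv:1907.03610.
\bibitem{Se} D. Serre,Ergence-free positive symmetric tensors and fluid dynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).
\end{thebibliography}

\end{document}
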